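\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\n}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\pO}{\partial\Omega}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ex}{ex}

\title[The linear law and hyperbolic fundamental groups]{On the singular set of minimizing harmonic maps into manifolds with hyperbolic fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}

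\begin{document}

\begin{abstract}
Let $u$ be a minimizing harmonic map from a smooth simply connected domain $\Omega\subset\R^n$ with connected boundary into a closed Riemannian manifold $\n$, and let $\vp$ be its trace. In every dimension $n\ge3$ we show:
\begin{enumerate}
\item if $\pi_1(\n)$ is Gromov hyperbolic, then
\[
\cH^{n-3}(\sing u)\le C\int_{\pO}|\nabla\vp|^2\log(2+|\nabla\vp|);
\]
\item if $\pi_1(\n)$ is finite or virtually $\Z$, then the logarithm can be omitted.
\end{enumerate}
Nothing is assumed about the curvature of $\n$. Some condition on the target is necessary: for an analytic metric on $\mathbb T^3\times\Sp^2$ there is no linear bound by $\int_{\pO}|\nabla\vp|^p$ for any $p\in[2,3)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge3$, be a bounded domain and let $\n$ be a smooth, closed, connected Riemannian manifold. A map $u\in W^{1,2}(\Omega,\n)$ is a \emph{minimizing harmonic map}, or a \emph{minimizer}, if no map with the same trace $\vp$ has smaller energy
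\[
E(u)=\int_\Omega|\nabla u|^2.
\]
Schoen and Uhlenbeck \cite{SU1} proved that a minimizer is smooth outside a relatively closed set $\sing u$ of dimension at most $n-3$. Naber and Valtorta \cite{NV} proved that this set has locally finite $\cH^{n-3}$ measure, with a bound that depends on the energy in an unspecified way.

For $n=3$ and $\n=\Sp^2$, the \emph{linear law} of Almgren and Lieb \cite{AL} bounds the number of singular points by a multiple of
\[
\cE=\int_{\pO}|\nabla\vp|^2 .
\]
Mazowiecka, Mi\'skiewicz and Schikorra \cite[Theorem 1.2]{MMS} extended it to all dimensions and all targets with finite fundamental group, in the form
\begin{equation}\label{eq:MMS}
\cH^{n-3}(\sing u)\le C\int_{\pO}|\nabla\vp|^{n-1},
\end{equation}
together with fractional variants. The case $k=3$ of their conjecture in \cite[Section 10.2]{MMS} is that the exponent $n-1$ can be lowered to $2$.

Both proofs use a universal bound for the energy of minimizers on interior balls. No such bound exists when $\pi_1(\n)$ is infinite: if $\gamma$ is the projection of a geodesic line in the universal cover, then $\gamma(Lx_1)$ is minimizing for every $L$. When the gradient has size $L$, the domain consists of about $L^n$ cells of size $1/L$, and each might carry a singular set of measure $L^{3-n}$. The total would be $L^3$, whereas the boundary energy is $L^2$. We show that this happens for some targets, and that hyperbolicity of the fundamental group prevents it.

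Recall that $\pi_1(\n)$ is \emph{hyperbolic} if, for some $\delta>0$, any four points of the universal cover satisfy
\begin{equation}\label{eq:four}
d(x,y)+d(z,w)\le\max\{d(x,z)+d(y,w),\ d(x,w)+d(y,z)\}+2\delta .
\end{equation}
This does not depend on the metric of $\n$. Examples are the \emph{virtually cyclic} groups (those that are finite or contain $\Z$ with finite index), free groups, fundamental groups of closed negatively curved manifolds, and finite free products of these.

Throughout, \emph{$\Omega$ is bounded, smooth and simply connected, and $\pO$ is connected}. Simple connectedness serves only to lift maps to the universal cover. In the next three statements $u\in W^{1,2}(\Omega,\n)$ is a minimizer with trace $\vp\in W^{1,2}(\pO,\n)$, and $C=C(\Omega,\n)$.

\begin{theorem}\label{th:hyp}
If $\pi_1(\n)$ is hyperbolic, then
\[
\cH^{n-3}(\sing u)\le C\int_{\pO}|\nabla\vp|^2\log(2+|\nabla\vp|).
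\]
For $n=3$ one also has $\#\sing u\le C\,\cE\log(2+\cE)$.
\end{theorem}

\begin{theorem}\label{th:cyc}
If $\pi_1(\n)$ is virtually cyclic, then
\[
\cH^{n-3}(\sing u)\le C\int_{\pO}|\nabla\vp|^2 .
\]
\end{theorem}

\begin{corollary}\label{co:n-1}
If $n\ge4$ and $\pi_1(\n)$ is hyperbolic, then \eqref{eq:MMS} holds.
\end{corollary}

Thus the inequality conjectured for finite fundamental groups also holds, for instance, for every metric on $\Sp^2\times\Sp^1$ or $\mathbb{RP}^3\#\mathbb{RP}^3$. Up to one logarithm it holds for every metric on the product of $\Sp^2$ with a surface of genus at least two. We do not know whether this logarithm is necessary, and we do not treat fractional boundary data.

The proof also shows that for these targets the Naber--Valtorta constant is almost linear in the energy.

\begin{theorem}\label{th:int}
Let $\pi_1(\n)$ be hyperbolic and let $u\colon B_2\to\n$ be a minimizer with energy $E$. Then
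\[
\cH^{n-3}(\sing u\cap B_1)\le C(n,\n)\,E\log(2+E).
\]
If $\pi_1(\n)$ is virtually cyclic, the logarithm can be omitted.
\end{theorem}

The hypothesis of hyperbolicity cannot simply be dropped; see Proposition \ref{pr:example}.

Harmonic maps of large energy between hyperbolic surfaces have nearly rank one on most of the domain, as shown by Wolf \cite{W} and Minsky \cite{Mi}. Our main step is a statement of this kind that uses only \eqref{eq:four}. Given $K$ points in the universal cover, we construct a $1$-Lipschitz self-map that factors through a tree and moves these points by $O(\log K)$. Composing $u$ with it gives a competitor of rank at most one, which can be glued to $u$ across a thin layer. Every cell containing a singular point loses a definite amount of energy in this operation, so the cost of the layer bounds the number of such cells.

Several ingredients come from earlier work. The self-map is built from Gromov's tree approximation \cite{GH} and the heavy path decomposition of Sleator and Tarjan \cite{ST}; for related extension theorems for large-scale Lipschitz maps see Lang \cite{La}. The gluing combines the embedding theorem of Bonk and Schramm \cite{BS} with the averaged projections of Federer--Fleming and Hardt--Lin \cite{HL}. The size of the cells is controlled by comparison with harmonic maps into $\Hy^m$, following the large-scale regularity method of homogenization theory \cite{AvL,AS}. At the boundary we use a Rellich identity, as in \cite{JK}.

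\subsection{Outline of the article}
Section \ref{s:reg} recalls the regularity theory and shows that singularities force the rank to exceed one. Section \ref{s:ext} contains the extension property and Section \ref{s:tree} the maps through trees. Interior and boundary estimates are proved in Sections \ref{s:int} and \ref{s:bdry}, and they are combined in Section \ref{s:law}. Section \ref{s:final} gives the counterexample.

\subsection{Notation}
We write $\pi\colon X\to\n$ for the universal Riemannian covering, $d$ for the distance in any target space, and $d_\Omega(z)=\dist(z,\pO)$. For a map $v$ defined on an open set $U$ we put
\[
\theta_v(x,r)=r^{2-n}\int_{U\cap B_r(x)}|\nabla v|^2 .
\]
The natural measure of a subset $A$ of $\R^n$ or of $\pO$ is $|A|$. Gradients of boundary maps are tangential. Constants may depend on $n$ and $\n$, and from Section \ref{s:bdry} on also on $\Omega$. In Sections \ref{s:ext}--\ref{s:law} the group $\pi_1(\n)$ is hyperbolic.

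\section{Partial regularity and the rank of a minimizer}\label{s:reg}

\subsection{Known results}
The following facts hold for every closed target.
\begin{enumerate}
\item[(F1)] For a minimizer $u$, the function $r\mapsto\theta_u(z,r)$ is nondecreasing as long as $B_r(z)$ lies in the domain. If $z\in\sing u$, it is at least $\eps_0=\eps_0(n,\n)>0$ for these radii \cite{SU1}.
\item[(F2)] Minimizers with bounded energy subconverge strongly in $W^{1,2}_{\rm loc}$ to a local minimizer \cite{Lu}. By (F1), interior limits of singular points are singular.
\item[(F3)] A minimizer in a half-ball whose trace on the flat part is constant is smooth up to the boundary near the center \cite{SU2}.
\item[(F4)] If $u$ is a minimizer in $B_1$ with energy at most $\Lambda$, then $\cH^{n-3}(\sing u\cap B_{1/2})\le C(\Lambda)$ \cite[Theorem 1.6]{NV}.
\end{enumerate}

We also use standard facts about hyperbolic space $\Hy^m$. Its distance is convex along pairs of geodesics, and projections onto closed convex sets are $1$-Lipschitz. Minimizers into $\Hy^m$ are smooth, and they are smooth up to the boundary if the domain and the data are smooth \cite{Ha,KS}. For harmonic maps $h,h'$ into $\Hy^m$, the functions $|\nabla h|$ and $d(h,h')$ are subharmonic, by Bochner's formula and \cite{SY}. So is the distance from $h$ to a closed convex set.

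\subsection{Lifts}
On a simply connected domain, a $W^{1,2}$ map into $\n$ has a $W^{1,2}$ lift to $X$ with the same energy density \cite{BC}. Two $W^{1/2,2}$ lifts $a,b$ of one map on a connected Lipschitz hypersurface differ by a deck transformation. Indeed, for small $\iota>0$ and each deck transformation $\gamma$, the $W^{1/2,2}$ function $\min\{d(a,\gamma b),\iota\}$ takes only the values $0$ and $\iota$, so it is constant.

Consequently, on $\Omega$ or on a half-ball, a lift minimizes among $X$-valued maps if and only if its projection is a minimizer. Comparison with local lifts of $\vp$ shows also that the trace of a lift of $u$ lies in $W^{1,2}(\pO,X)$ and has energy density $|\nabla\vp|^2$. \emph{From now on $u$ and $\vp$ denote these lifts.}

Two maps $u,v$ have the same trace when $d(u,v)\in W^{1,2}_0$. On balls and cubes $Q$, and on $Q=\pO$, we use the Poincar\'e inequality
\[
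\min_p\int_Q d(u,p)^2\le C(\diam Q)^2\int_Q|\nabla u|^2 .
\]

\subsection{The rank-one excess}
The quantity
\[
\ex(u)=|\nabla u|^2-\max_{|\xi|=1}|\partial_\xi u|^2\ge0
\]
vanishes exactly where $\nabla u$ has rank at most one.

\begin{lemma}\label{la:excess}
If $u$ is a minimizer in $B_1$ with energy at most $\Lambda$, then
\[
\cH^{n-3}(\sing u\cap B_{1/2})\le C(\Lambda)\int_{B_1}\ex(u).
\]
\end{lemma}

\begin{proof}
By (F4) it suffices to bound the integral from below when $B_{1/2}$ contains a singular point. If there is no positive lower bound, (F2) gives a singular local minimizer whose excess vanishes almost everywhere. This property passes to tangent maps, since they are strong limits.

Federer's dimension reduction, as in \cite{SU1}, now produces a nonconstant smooth harmonic map $\Psi\colon\Sp^{k-1}\to\n$ of rank at most one, with $3\le k\le n$. For such a map the term of Bochner's formula that contains the curvature of $\n$ vanishes. Hence
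\[
\int_{\Sp^{k-1}}|\nabla d\Psi|^2+(k-2)|d\Psi|^2=0,
\]
which is a contradiction.
\end{proof}

\section{An extension property for hyperbolic covers}\label{s:ext}

\subsection{Embedding into hyperbolic space}
Bonk and Schramm \cite[Theorem 1.1]{BS} proved the following. Let a geodesic space satisfy \eqref{eq:four}, and suppose that for some $0<r<r'$ every ball of radius $r'$ is covered by a bounded number of balls of radius $r$. Then, after its metric is multiplied by a constant, it admits a map into a convex subset $Y_0$ of some $\Hy^{m_0}$ which changes distances by a bounded amount and whose image comes within a bounded distance of every point of $Y_0$.

This applies to $X$, which covers a closed manifold. Multiplying the metric of $\n$ by a constant does not affect our statements, so we do this once and for all.

\begin{lemma}\label{la:embed}
There are a closed convex set $Y\subset\Hy^m$ and a bi-Lipschitz embedding $f\colon X\to Y$ such that
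\[
|d(f(y),f(y'))-d(y,y')|\le C\quad(y,y'\in X),\qquad \dist(z,f(X))\le C\quad(z\in Y).
\]
\end{lemma}

\begin{proof}
Let $f_0$ be the map of Bonk and Schramm. Take a uniformly Lipschitz partition of unity $(\phi_s)$ subordinate to unit balls around the points $s$ of a net in $X$. Let $f_1(y)\in\overline{Y_0}$ be the barycenter of the points $f_0(s)$ with weights $\phi_s(y)$. Then $f_1$ is Lipschitz and at bounded distance from $f_0$. In particular, for some $C_1$, we have $d(f_1(y),f_1(y'))\ge\frac12d(y,y')$ whenever $d(y,y')\ge C_1$.

Next we find a bounded Lipschitz map $F\colon X\to\R^k$ with $|F(y)-F(y')|\ge c\,d(y,y')$ whenever $d(y,y')\le C_1$. The covering $\pi$, followed by a Euclidean embedding of $\n$, handles distances up to some $\iota>0$. Color a maximal $\iota/4$-separated subset of $X$ with finitely many colors, so that points of one color are more than $C_1+\iota$ apart. For each color add a coordinate: the distance to that color class, truncated at $\iota$. If $\iota\le d(y,y')\le C_1$, one of these coordinates is at most $\iota/4$ at $y$ and at least $3\iota/4$ at $y'$.

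Put $f=(f_1,F)$ in Fermi coordinates around $\Hy^{m_0}\subset\Hy^{m_0+k}$. On a tube of bounded radius these coordinates are bi-Lipschitz with respect to the product metric. For $Y$ take the closed neighborhood of $Y_0$ of radius $\sup|F|$.
\end{proof}

We enlarge $\delta$ so that \eqref{eq:four} also holds in $Y$.

\subsection{Projection onto the cover}
The next theorem takes the place of the extension theorem of Hardt and Lin \cite[Theorem 6.2]{HL}, in which the target is compact.

\begin{theorem}[Extension property]\label{th:ext}
Let $U\subset\R^n$ be bounded and open, $A\subset U$ measurable, and $V\in W^{1,2}(U,Y)$. There is $v\in W^{1,2}(U,X)$ such that
\[
\int_A|\nabla v|^2\le C\int_A|\nabla V|^2,\qquad d(v(x),y)\le C\,d(V(x),f(y))
\]
for almost every $x\in U$ and all $y\in X$. The constant does not depend on $U$ or $A$.
\end{theorem}

\begin{proof}
Write $\varrho(z)=\dist(z,f(X))$ and fix a small $\eps>0$ depending on $\n$ and $f$.

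\textsc{Step 1 (a retraction near $f(X)$).}
Embed $\n$ in a Euclidean space, and extend $\pi\circ f^{-1}$ to a Lipschitz map $\Pi$ from $Y$ to that space. If $\varrho(z)<3\eps$, choose $y$ with $d(z,f(y))<3\eps$. Project $\Pi(z)$ to its nearest point in $\n$, and let $P_0(z)$ be the lift of that point closest to $y$. For small $\eps$ this does not depend on $y$. The map $P_0$ is locally $C$-Lipschitz, and $d(P_0(z),y')\le C\,d(z,f(y'))$ for all $y'\in X$.

\textsc{Step 2 (a two-dimensional complex).}
Choose $S\subset X$ so that $f(S)$ is a maximal $\eps$-separated subset of $f(X)$, and put
\[
\mu_s(z)=\bigl(2\varrho(z)+2\eps-d(z,f(s))\bigr)_+\qquad(s\in S,\ z\in Y).
\]
These functions are $3$-Lipschitz, and $\max_s\mu_s(z)\ge\eps$. The set $\{s:\mu_s(z)>0\}$ has bounded cardinality and diameter at most $C(\varrho(z)+\eps)\le C_0$.

Let $\Sigma$ be the simplicial complex of probability vectors on $S$ whose support has at most three points and diameter at most $C_0$. Define $\kappa\colon\Sigma\to X$ by sending vertices to themselves and edges to minimizing geodesics, and then filling the triangles. The fillings can be chosen uniformly Lipschitz, because modulo deck transformations the boundary loops form a relatively compact family of uniformly Lipschitz contractible loops. Small triangles are filled by geodesic cones.

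\textsc{Step 3 (a random projection).}
Let $(a_s)$ be independent and uniformly distributed in $[1,2]$. Denote by $\nu_1(z)\ge\nu_2(z)\ge\dots$ the numbers $a_s\mu_s(z)$ in decreasing order, followed by zeros. The gap $g=\nu_1-\nu_4$ is uniformly Lipschitz. Where $g(z)>0$, let $\beta(z)\in\Sigma$ be the probability vector proportional to $((a_s\mu_s(z)-\nu_4(z))_+)_s$. Its local Lipschitz constant is at most $C/g(z)$.

Suppose that $g(z)<t\le\eps/2$. Then four of the variables $a_s\mu_s(z)$ lie in an interval of length $t$, and each of them has $\mu_s(z)\ge\eps/4$. Such variables have bounded densities, so this event has probability at most $Ct^3$. Therefore
\begin{equation}\label{eq:gap}
\sup_{z\in Y}\mathbb E\,g(z)^{-2}\le C .
\end{equation}

If $\varrho(z)\le2\eps$, then $P_0(z)$ and $\kappa(\beta(z))$ are at distance at most $C\eps$, with $C$ independent of $\eps$. They thus lie in a small convex ball. Define $P(z)=P_0(z)$ if $\varrho(z)\le\eps$, and $P(z)=\kappa(\beta(z))$ if $\varrho(z)\ge2\eps$. In between, let $P(z)$ be the point with parameter $\varrho(z)/\eps-1$ on the short geodesic joining these two points. The local Lipschitz constant of $P$ is at most $C(1+1/g)$. Moreover $d(P(z),y)\le C\,d(z,f(y))$ for all $y$. For $\varrho(z)\le\eps$ this is Step 1, and otherwise it follows from $d(f(P(z)),z)\le C$ and $d(z,f(y))\ge\eps$.

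By \eqref{eq:gap} and Fubini's theorem we can choose $(a_s)$ so that $g(V)>0$ almost everywhere, $|\nabla V|/g(V)\in L^2(U)$, and
\[
\int_A g(V)^{-2}|\nabla V|^2\le C\int_A|\nabla V|^2 .
\]
On almost every line parallel to an axis, $g(V)$ is locally absolutely continuous with locally integrable logarithmic derivative, so it has no zeros. Hence $v=P\circ V$ is locally absolutely continuous on these lines, and it has the required properties.
\end{proof}

\subsection{Gluing and the Caccioppoli inequality}

\begin{corollary}\label{co:glue}
Let $u\colon U\to X$ be a minimizer and let $v\in W^{1,2}(U,X)$. If $\eta\colon U\to[0,1]$ is Lipschitz and $\eta\,d(u,v)\in W^{1,2}_0(U)$, then
\begin{equation}\label{eq:glue}
\int_{\{\eta=1\}}\bigl(|\nabla u|^2-|\nabla v|^2\bigr)
\le C\int_{\{0<\eta<1\}}\bigl(|\nabla u|^2+|\nabla v|^2+d(u,v)^2|\nabla\eta|^2\bigr).
\end{equation}
If $v\in W^{1,2}(U\cap B_{2r}(x),X)$ agrees with $u$ on $\partial U\cap B_{2r}(x)$, then
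\begin{equation}\label{eq:cacc}
\theta_u(x,r)\le C\theta_v(x,2r)+Cr^{-n}\int_{U\cap B_{2r}(x)}d(u,v)^2 .
\end{equation}
\end{corollary}

\begin{proof}
Let $V$ be the point with parameter $\eta$ on the geodesic from $f(u)$ to $f(v)$. By convexity of the distance,
\[
|\nabla V|\le C(|\nabla u|+|\nabla v|+d(u,v)|\nabla\eta|).
\]
Theorem \ref{th:ext} with $A=\{0<\eta<1\}$ gives a map $w$ with $d(w,u)\le C\eta\,d(u,v)$ and $d(w,v)\le C(1-\eta)d(u,v)$. Comparing $u$ with $w$ proves \eqref{eq:glue}.

Now use cutoffs between $B_s(x)$ and $B_t(x)$, where $r\le s<t\le2r$, and fill the hole. For the energy $I(s)$ of $u$ in $U\cap B_s(x)$ this gives
\[
I(s)\le\vartheta I(t)+C\int_{U\cap B_{2r}(x)}\bigl(|\nabla v|^2+(t-s)^{-2}d(u,v)^2\bigr)
\]
with a fixed $\vartheta<1$. The iteration lemma \cite[Chapter V, Lemma 3.1]{G} yields \eqref{eq:cacc}.
\end{proof}

\section{Contractions through trees}\label{s:tree}

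The constant factor lost in Theorem \ref{th:ext} is acceptable only in thin layers. Elsewhere we need maps that do not increase the energy at all.

\begin{lemma}\label{la:tree}
Let $A,B\in\{X,Y\}$. Suppose that $a_0,\dots,a_K\in A$ and $b_0,\dots,b_K\in B$ satisfy $|d(a_i,a_l)-d(b_i,b_l)|\le c$ for all $i,l$. Then there are a finite metric tree $T$ and $1$-Lipschitz maps $\tau\colon A\to T$ and $j\colon T\to B$ such that $R=j\circ\tau$ satisfies
\[
d(R(a_i),b_i)\le2c+C\delta\log(2+K)\qquad\text{for all }i.
\]
\end{lemma}

\begin{proof}
Gromov's tree approximation \cite[Chapter 2, Theorem 12]{GH} gives a finite metric tree $T$, spanned by points $t_0,\dots,t_K$, with
\[
d(a_i,a_l)-C\delta\log(2+K)\le d(t_i,t_l)\le d(a_i,a_l).
\]
A finite metric tree is an injective metric space, so $a_i\mapsto t_i$ extends to a $1$-Lipschitz map $\tau\colon A\to T$. With $c'=c+C\delta\log(2+K)$ we have $|d(t_i,t_l)-d(b_i,b_l)|\le c'$.

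Root $T$ at $t_0$. Follow a path from the root to a leaf, always choosing a branch with the largest number of leaves. This is the arc of generation $1$. Repeat the procedure in each branch attached to it to get the arcs of generation $2$, and so on. A branch that is not chosen contains at most half of the available leaves. Hence there are at most $1+\log_2(K+1)$ generations.

Put $j(t_0)=b_0$. Suppose that $j(v)$ is already defined at the initial point of an arc $[v,t_i]$. Along this arc, let $j$ move with unit speed on a geodesic from $j(v)$ to $b_i$, and stop if it reaches $b_i$. The resulting map is $1$-Lipschitz. We claim that if $s$ lies on an arc of generation $k$ and $s\in[t_0,t_l]$, then
\begin{equation}\label{eq:inv}
d(j(s),b_l)\le d(s,t_l)+2c'+2\delta k .
\end{equation}
This holds at the root with $k=0$. Let $s\in[v,t_i]$, and assume that it holds at $v$ with $k-1$. We have
\[
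d(j(s),b_i)\ge d(b_0,b_i)-d(t_0,s)\ge d(s,t_i)-c',
\]
and therefore
\begin{equation}\label{eq:second}
d(b_i,b_l)-d(j(s),b_i)\le d(t_i,t_l)-d(s,t_i)+2c'\le d(s,t_l)+2c' .
\end{equation}
If $j(s)=b_i$, this proves \eqref{eq:inv}. Otherwise $j(s)$ lies on a geodesic from $j(v)$ to $b_i$, at distance $d(v,s)$ from $j(v)$. Applying \eqref{eq:four} to $d(j(s),b_l)+d(j(v),b_i)$ gives
\[
d(j(s),b_l)\le\max\{d(j(v),b_l)-d(v,s),\ d(b_i,b_l)-d(j(s),b_i)\}+2\delta .
\]
Since $d(v,t_l)=d(v,s)+d(s,t_l)$, the induction hypothesis and \eqref{eq:second} prove \eqref{eq:inv}. The lemma follows by taking $s=t_l$.
\end{proof}

\begin{lemma}\label{la:line}
If $\pi_1(\n)$ is virtually cyclic, there are $1$-Lipschitz maps $\tau\colon X\to\R$ and $j\colon\R\to X$ such that $R=j\circ\tau$ satisfies $d(R(y),y)\le C$ for all $y\in X$.
\end{lemma}

\begin{proof}
If $X$ is compact, take constant maps. Otherwise $X$ contains a geodesic line $j\colon\R\to X$. As $X$ is quasi-isometric to $\R$, it lies within a bounded distance of this line. Let $\tau$ be a $1$-Lipschitz extension of $j^{-1}$.
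\end{proof}

If $R$ is defined on $X$ and comes from either lemma, then every Sobolev map $u$ into $X$ satisfies
\begin{equation}\label{eq:rank}
|\nabla(R\circ u)|^2\le|\nabla u|^2-\ex(u)\qquad\text{almost everywhere.}
\end{equation}
Indeed, on the set where $\tau(u)$ belongs to a given edge, $R\circ u$ agrees with a $1$-Lipschitz curve composed with $b\circ u$, where $b\colon X\to\R$ is $1$-Lipschitz. Since $b\circ u$ is scalar,
\[
|\nabla(b\circ u)|=\max_{|\xi|=1}|\partial_\xi(b\circ u)|\le\max_{|\xi|=1}|\partial_\xi u| .
\]

\section{Estimates in the interior}\label{s:int}

\subsection{Harmonic approximation at large energy}
For an open set $U$ put $U^t=\{x:\dist(x,\R^n\setminus U)>t\}$.

\begin{lemma}\label{la:approx}
There is $L_0\ge3$ with the following property. Let $U\subset B_1$ be open, $L\ge L_0$, and $L^{-1/2}\le\lambda\le1$. If $u\colon U\to X$ is a minimizer with energy at most $L^2$, then there is a harmonic map $h\colon U^\lambda\to\Hy^m$ such that
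\[
\int_{U^\lambda}d(f(u),h)^2+\bigl(|\nabla u|-|\nabla h|\bigr)^2\le C\lambda^{-1}L\log L .
\]
\end{lemma}

\begin{proof}
Consider the cubes $Q\subset U$ of a grid with side $1/L$. There are at most $CL^n$ of them, and they cover $U^{\lambda/2}$. By the Poincar\'e inequality we can choose $y_Q\in X$ with $\sum_Q\int_Qd(u,y_Q)^2\le C$. Lemma \ref{la:tree} gives $1$-Lipschitz maps $R_1\colon X\to Y$ and $R_2\colon Y\to X$ with
\[
d(R_1(y_Q),f(y_Q))+d(R_2(f(y_Q)),y_Q)\le C\log L .
\]
The map $V=R_1\circ u$ is bounded, $|\nabla V|\le|\nabla u|$, and
\begin{equation}\label{eq:close}
\int_{U^{\lambda/2}}d(V,f(u))^2+d(R_2(V),u)^2\le C\log^2L .
\end{equation}
Put $\ell=L^{-1}\log L$, which is at most $\lambda/4$ when $L_0$ is large. The set $U^{\lambda/2}\setminus U^\lambda$ contains at least $\lambda/(4\ell)$ disjoint layers $U^t\setminus U^{t+\ell}$. On one of them,
\[
\int_{U^t\setminus U^{t+\ell}}|\nabla u|^2+\ell^{-2}d(R_2(V),u)^2\le C\frac\ell\lambda L^2=C\omega,
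\qquad \omega=\lambda^{-1}L\log L .
\]
Let $U'=U^{t+\ell}$, and let $h$ minimize the energy among $Y$-valued maps that equal $V$ outside $U'$. Since $Y$ is convex, $h$ is harmonic in $U'$. Apply \eqref{eq:glue} to $v=R_2\circ h$, with a cutoff across the chosen layer. As $R_2$ is $1$-Lipschitz,
\begin{equation}\label{eq:almost}
\int_{U'}|\nabla u|^2\le\int_{U'}|\nabla h|^2+C\omega .
\end{equation}

Let $W$ be the pointwise midpoint of $V$ and $h$. Its energy in $U'$ is at least that of $h$. On the other hand, convexity of the distance and the midpoint inequality of \cite[Section 2.2]{KS} give
\[
|\nabla W|\le\frac{|\nabla u|+|\nabla h|}2,\qquad
\int_{U'}|\nabla W|^2\le\int_{U'}\frac{|\nabla u|^2+|\nabla h|^2}2-\frac{|\nabla d(V,h)|^2}4 .
\]
Together with \eqref{eq:almost}, these imply
\[
\int_{U'}\bigl(|\nabla u|-|\nabla h|\bigr)^2+|\nabla d(V,h)|^2\le C\omega .
\]
The function $d(V,h)$ vanishes outside $U'\Subset B_1$. The Poincar\'e inequality and \eqref{eq:close} finish the proof.
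\end{proof}

\begin{lemma}[Large-scale Lipschitz estimate]\label{la:lip}
If $u$ is a minimizer in $B_r(z)$, then
\[
\theta_u(z,s)\le C\bigl(1+(s/r)^2\theta_u(z,r)\bigr)\qquad\text{for }0<s\le r.
\]
\end{lemma}

\begin{proof}
Let $r=1$, and let $A_k^2$ be the mean of $|\nabla u|^2$ over $B_{2^{-k}}(z)$. Put $A=2\max\{A_0,A_1\}$ and fix a large constant $K_0$. If $A<K_0$, the claim follows from (F1), so assume $A\ge K_0$.

Suppose that $A_k\le A$ and $2^{-k}A\ge K_0$. Apply Lemma \ref{la:approx} to the rescaled ball $B_{2^{-k}}(z)$, with $L=C2^{-k}A$ and $\lambda=\frac12$. The means of the subharmonic function $|\nabla h|^2$ over concentric balls increase with the radius. Since $(L\log L)^{1/2}\le CL^{2/3}$, we obtain
\[
A_{k+2}\le A_{k+1}+CA\,(2^{-k}A)^{-1/3}.
\]
Summed over all $k$ with $2^{-k}A\ge K_0$, the errors amount to at most $CK_0^{-1/3}A\le A/2$. By induction, $A_k\le A$ for all these $k$. This proves the claim for $s\ge K_0/A$, and (F1) covers the smaller radii.
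\end{proof}

\subsection{Counting singular cells}
In the next statement $s$ is the size of a cell, and $a$ plays the role of the perimeter of the region.

\begin{proposition}\label{pr:count}
Let $u$ be a minimizer in a bounded open set $U$. Let $\rho\colon\R^n\to[0,\infty)$ be $1$-Lipschitz and vanish outside $U$. Suppose that, for some $a,s,\Lambda>0$,
\begin{enumerate}
\item[(i)] $|\{0<\rho<t\}|\le at$ for all $t>0$;
\item[(ii)] $\theta_u(z,s)\le\Lambda$ whenever $\rho(z)\ge2s$.
\end{enumerate}
Then
\[
\cH^{n-3}(\sing u\cap\{\rho\ge2s\})\le C(\Lambda)\,as^{-2}D,\qquad D=\log(3+as^{1-n}).
\]
If $\pi_1(\n)$ is virtually cyclic, this holds with $D=1$.
\end{proposition}

\begin{proof}
By scaling we may take $s=1$. Let $Z$ be a maximal $\frac12$-separated subset of $\{\rho\ge2\}$, and let $Z_0=\{z\in Z:\rho(z)<D+3\}$. The balls $B_{1/4}(z)$ with $z\in Z_0$ are disjoint and lie in $\{0<\rho<D+4\}$. Hence $\#Z_0\le CaD$.

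For $z\in Z_0$ choose $y_z\in X$ with $\int_{B_1(z)}d(u,y_z)^2\le C\Lambda$. Since $\log(2+CaD)\le CD$ in the general case, Lemma \ref{la:tree} gives $R\colon X\to X$ with $d(R(y_z),y_z)\le CD$. In the virtually cyclic case we use Lemma \ref{la:line} instead. In both cases
\[
\int_{B_1(z)}d(u,R(u))^2\le C(\Lambda)D^2\qquad(z\in Z_0).
\]
Apply \eqref{eq:glue} with $v=R\circ u$ and $\eta=\min\{1,(\rho-2)_+/D\}$. The set $\{0<\eta<1\}$ is covered by the balls $B_1(z)$ with $z\in Z_0$. By \eqref{eq:rank},
\[
\int_{\{\rho\ge D+2\}}\ex(u)\le C(\Lambda)\,\#Z_0\le C(\Lambda)\,aD .
\]
For $z\in Z\setminus Z_0$, the balls $B_1(z)$ lie in $\{\rho\ge D+2\}$ and have bounded overlap. Use Lemma \ref{la:excess} on these balls and (F4) on the remaining ones. The balls $B_{1/2}(z)$ with $z\in Z$ cover $\{\rho\ge2\}$, so summing proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:int}]
If $E<\eps_0$, there are no singular points in $B_1$. Otherwise apply Proposition \ref{pr:count} with $\rho(z)=(\frac32-|z|)_+$, $a=C(n)$ and $s=\min\{\frac14,E^{-1/2}\}$. Condition (ii) follows from Lemma \ref{la:lip} on $B_{1/2}(z)$.
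\end{proof}

\section{Estimates at the boundary for data in $W^{1,2}$}\label{s:bdry}

We return to a minimizer $u\colon\Omega\to X$ with trace $\vp\in W^{1,2}(\pO,X)$, and write $\Phi(t)=t^2\log(2+t)$. The Green function and the Poisson kernel of $\Omega$ satisfy the classical bounds \cite{GW}
\begin{equation}\label{eq:green}
\mathcal G(z,y)\le C\,d_\Omega(y)|z-y|^{1-n},\qquad \mathcal P(z,y)\le C\,d_\Omega(z)|z-y|^{-n}.
\end{equation}

\subsection{The harmonic extension in $\Hy^m$}

\begin{lemma}\label{la:H}
There are a harmonic map $H\in W^{1,2}(\Omega,Y)$ with trace $\psi=f\circ\vp$ and a lower semicontinuous function $M\colon\pO\to[0,\infty]$ such that
\begin{gather}
\theta_H(x,r)\le Cr^2M(x)^2\qquad(x\in\pO,\ r>0),\label{eq:HM}\\
\int_{\pO}M^2\le C\cE,\qquad\int_{\pO}\Phi(M)\le C\int_{\pO}\Phi(|\nabla\vp|).\label{eq:M}
\end{gather}
\end{lemma}

\begin{proof}
\textsc{Step 1 (reduction).}
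Let $q=2(n-1)/n\in(1,2)$. For $g\ge0$ on $\pO$ define the lower semicontinuous function
\[
M_g(x)=\sup_{r>0}\Bigl(r^{1-n}\int_{\pO\cap B_r(x)}g^q\Bigr)^{1/q}.
\]
The Poisson operator maps $L^1(\pO)$ to weak $L^{n/(n-1)}(\Omega)$ and $L^\infty$ to $L^\infty$. By interpolation it maps $L^q(\pO)$ to $L^2(\Omega)$. Use this for the part of $g$ in $B_{2r}(x)$, and \eqref{eq:green} on dyadic annuli for the rest. This gives
\begin{equation}\label{eq:poisson}
\int_{\Omega\cap B_r(x)}(\mathcal Pg)^2\le Cr^nM_g(x)^2 .
\end{equation}
Since $q<2$, the maximal inequality $|\{M_g>t\}|\le Ct^{-q}\int_{\{g>ct\}}g^q$ implies $\int M_g^2\le C\int g^2$ and $\int\Phi(M_g)\le C\int\Phi(g)$. We may thus take $M=M_g$ once we have found $H$ and $g$ with
\begin{equation}\label{eq:g}
|\nabla H|\le\mathcal Pg,\qquad\int_{\pO}g^2\le C\int_{\pO}|\nabla\psi|^2,\qquad\int_{\pO}\Phi(g)\le C\int_{\pO}\Phi(|\nabla\psi|).
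\end{equation}

\textsc{Step 2 (smooth data).}
Suppose first that $\psi\colon\pO\to\Hy^m$ is smooth. Let $H$ be its minimizing extension, and let $g=|\nabla H|$ on $\pO$. Subharmonicity gives the first part of \eqref{eq:g}. Contracting $\psi$ along geodesics, within a collar, to the point given by the Poincar\'e inequality shows that $E(H)\le C\int_{\pO}|\nabla\psi|^2$.

The tensor $|\nabla H|^2\delta_{ij}-2\langle\partial_iH,\partial_jH\rangle$ is divergence free. Test it with $\zeta$ times a fixed smooth extension of the outer normal, where $\zeta\ge0$ is Lipschitz. We get the Rellich inequality
\begin{equation}\label{eq:rellich}
\int_{\pO}\zeta g^2\le2\int_{\pO}\zeta|\nabla\psi|^2+C\int_\Omega(\zeta+|\nabla\zeta|)|\nabla H|^2 .
\end{equation}
The choice $\zeta=1$ proves the second part of \eqref{eq:g}.

For $t>0$ and $O=\{M_g>t\}$ we claim that
\begin{equation}\label{eq:level}
\int_Og^2\le C\int_O|\nabla\psi|^2+Ct^2|O| .
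\end{equation}
If $O=\pO$, this has just been proved. Otherwise cover $O$ by Whitney balls $B_{r_i}(x_i)$, with $x_i\in O$ and $r_i=\frac1{10}\dist(x_i,\pO\setminus O)$, whose doubles have bounded overlap. Applying \eqref{eq:poisson} at a point of $\pO\setminus O$ nearest to $x_i$ shows that $H$ has energy at most $Cr_i^nt^2$ in $\Omega\cap B_{2r_i}(x_i)$. Now use \eqref{eq:rellich} with a cutoff for each ball and sum. Since $\sum r_i^{n-1}\le C|O|$, this proves \eqref{eq:level}.

Integrating \eqref{eq:level} against $dt/(2+t)$ gives
\[
\int_{\pO}g^2\log(1+M_g/2)\le C\int_{\pO}|\nabla\psi|^2\log(2+M_g)+C\int_{\pO}M_g^2 .
\]
We have $g\le CM_g$, and $a^2\log(2+b)\le\Phi(a)+b^2$ for all $a,b\ge0$. The last part of \eqref{eq:g} follows.

\textsc{Step 3 (approximation).}
For $\psi=f\circ\vp$, project onto large balls of $\Hy^m$ and mollify in a global chart. This gives smooth $\psi_i\to\psi$ in $L^2$ such that the upper limits of the right-hand sides in \eqref{eq:g} are controlled by those for $\psi$. Along a subsequence, $g_i\rightharpoonup g$ in $L^2$. The extensions $H_i$ have bounded energy and locally bounded gradients, so they subconverge locally smoothly to a harmonic map $H$ with trace $\psi$. All three estimates pass to the limit, the last because $\Phi$ is convex. Finally, $\dist(H_i,Y)\le\mathcal P(d(\psi_i,\psi))\to0$, so $H$ takes values in $Y$.
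\end{proof}

Theorem \ref{th:ext} turns $H$ into a competitor for $u$. Together with \eqref{eq:HM} and \eqref{eq:M} this gives
\begin{equation}\label{eq:global}
E(u)\le CE(H)\le C\min_{\pO}M^2\le C\cE .
\end{equation}

\subsection{Energy growth at the boundary}
The following estimate replaces the universal energy bound available for finite fundamental groups.

\begin{proposition}\label{pr:growth}
For all $x\in\pO$ and $r>0$,
\[
\theta_u(x,r)\le C\bigl(1+r^2M(x)^2\bigr).
\]
\end{proposition}

\begin{proof}
Fix $x$ with $M=M(x)<\infty$. Let $\alpha=13/14$ and $r_*=4\diam\Omega$. Put $w=d(f(u),H)\in W^{1,2}_0(\Omega)$ and
\[
a(r)=\Bigl(r^{-n}\int_{\Omega\cap B_r(x)}w^2\Bigr)^{1/2},\qquad L(r)=L_1+\theta_u(x,r)^{1/2}+rM,
\]
where $L_1\ge L_0$ is a large constant. Apply Theorem \ref{th:ext} to $H$ with $A=\Omega\cap B_{2r}(x)$, and insert the resulting map into \eqref{eq:cacc}. This gives
\begin{equation}\label{eq:La}
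L(r)\le C\bigl(1+a(2r)+rM\bigr).
\end{equation}

\textsc{Step 1 (decay).}
We show that for $r\le r_*$ and $0<\tau\le\frac18$,
\begin{equation}\label{eq:decay}
a(\tau r)\le C\tau a(r)+C\tau^{-n/2}L(r)^\alpha,\qquad a(r_*)\le CL(r_*)^\alpha .
\end{equation}
Rescale so that $x=0$ and $r=1$. The rescaled domains, still denoted by $\Omega$, are uniformly smooth. Put $U=\Omega\cap B_1$, $L=L(r)$ and $\lambda=L^{-1/7}$. Then $\|\nabla w\|_{L^2(U)}\le CL$, and $\lambda$ is small by the choice of $L_1$. With $h$ from Lemma \ref{la:approx}, the function $\bar w=d(h,H)$ is subharmonic in $U^\lambda$, and
\[
\|w-\bar w\|_{L^2(U^\lambda)}\le C(L^{8/7}\log L)^{1/2}\le CL^{9/14}.
\]
Let $\phi=w\mathbf 1_{B_\tau}$, and let $G\ge0$ solve $-\Delta G=\phi$ in $\Omega$ with zero boundary values. Let $\eta\in C_c^\infty(B_{1/2},[0,1])$ equal $1$ on $B_{1/4}$. Since $G$ is bounded by the Newtonian potential of $\phi$, local elliptic estimates give $\|\eta G\|_{W^{2,2}(\Omega)}\le C\|\phi\|_2$. Integration by parts yields
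\begin{equation}\label{eq:dual}
\|\phi\|_2^2=\int_\Omega\nabla w\cdot\nabla(\eta G)+\int_\Omega w\,(2\nabla\eta\cdot\nabla G+G\Delta\eta).
\end{equation}
On $\Omega\setminus B_{3/16}$ the function $G$ is harmonic, and \eqref{eq:green} bounds it there by $C\tau\|\phi\|_1\le C\tau^{1+n/2}\|\phi\|_2$. As $G=0$ on $\pO$, the same bound holds for $\nabla G$ on the support of $\nabla\eta$. Hence the last integral in \eqref{eq:dual} is at most $C\tau^{1+n/2}\|\phi\|_2\|w\|_{L^2(U)}$.

For the other integral take a smooth cutoff $\chi$ which vanishes on $\{d_\Omega<2\lambda\}$, equals $1$ on $\{d_\Omega>3\lambda\}$, and satisfies $|\nabla^k\chi|\le C\lambda^{-k}$ for $k=1,2$. The function $\zeta=\chi\eta G$ is nonnegative and compactly supported in $U^\lambda$, so $\int\bar w\Delta\zeta\ge0$. Therefore
\[
\int\nabla w\cdot\nabla\zeta\le\int(\bar w-w)\Delta\zeta\le CL^{9/14}\lambda^{-2}\|\phi\|_2=CL^\alpha\|\phi\|_2 .
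\]
The Poincar\'e inequality on normal segments and the trace inequality on the level sets of $d_\Omega$ give
\[
\int_\Omega|\nabla(\eta G-\zeta)|^2\le C\int_{\{d_\Omega<3\lambda\}}|\nabla(\eta G)|^2\le C\lambda\|\phi\|_2^2 .
\]
So $\eta G-\zeta$ contributes at most $CL\lambda^{1/2}\|\phi\|_2=CL^\alpha\|\phi\|_2$. This proves the first part of \eqref{eq:decay}.

For $r=r_*$ the rescaled domain lies in $B_{1/4}$. Repeat the argument with $\phi=w$. The last integral in \eqref{eq:dual} then vanishes, and the second part of \eqref{eq:decay} follows.

\textsc{Step 2 (iteration).}
Use \eqref{eq:decay} and \eqref{eq:La} at the radius $r/2$, with $\tau=2\sigma$. As $\alpha<1$, Young's inequality gives
\[
a(\sigma r)\le C_2\sigma\,a(r)+C(\sigma)\bigl(1+(rM)^\alpha\bigr)\qquad(r\le r_*,\ \sigma\le\tfrac1{16}),
\]
with $C_2$ independent of $\sigma$. Fix $\sigma$ so that $C_2\sigma\le\frac12\sigma^\alpha$. By \eqref{eq:decay} and \eqref{eq:global}, $a(r_*)\le C(1+(r_*M)^\alpha)$. For a sufficiently large $C_3\ge2\sigma^{-\alpha}C(\sigma)$, induction now gives
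\[
a(r)\le C_3\bigl(1+(rM)^\alpha\bigr)\qquad\text{for }r=\sigma^kr_*,\ k\ge0 .
\]
With a larger constant this holds for all $r\le r_*$. The proposition follows from \eqref{eq:La} for $r\le r_*/2$, and from \eqref{eq:global} for larger $r$.
\end{proof}

\subsection{Regularity for almost constant boundary data}
The next compactness argument follows those of \cite{AL} and \cite[Section 7]{MMS}, with the energy bound now taken as a hypothesis.

\begin{lemma}\label{la:small}
Given $\Lambda,\eps>0$, there are $\sigma\in(0,\frac14)$ and $\eps_1,r_0>0$ with the following property. Let $x\in\pO$ and $r\le r_0$, and let $v\in W^{1,2}(\Omega\cap B_r(x),X)$ agree with $\vp$ on $\pO\cap B_r(x)$. If $\theta_u(x,r)\le\Lambda$ and $\theta_v(x,r)\le\eps_1$, then $\theta_u(x,\sigma r)\le\eps$.
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the class of minimizers in the half-ball $B_1^+$ which have energy at most $\Lambda$ and constant trace on the flat part.

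\textsc{Step 1 (compactness).}
Suppose that domains $\Omega_i$ converge locally in $C^1$ to the upper half-space. Let $u_i$ be minimizers in $\Omega_i\cap B_1$ with energy at most $\Lambda$. Let $v_i$ agree with $u_i$ on $\partial\Omega_i\cap B_1$ and have energy tending to zero.

After applying deck transformations and passing to a subsequence, $v_i$ converges locally in $L^2$ to a constant $p$. The functions $d(u_i,v_i)$, extended by zero, are bounded in $W^{1,2}(B_1)$. By (F2) we may assume that $u_i\to u_\infty$ strongly in $W^{1,2}_{\rm loc}(B_1^+)$, and that
\begin{equation}\label{eq:L2}
d(u_i,v_i)\mathbf 1_{\Omega_i}\to d(u_\infty,p)\mathbf 1_{B_1^+}\quad\text{in $L^2(B_1)$ and weakly in $W^{1,2}(B_1)$.}
\end{equation}
In particular $u_\infty=p$ on the flat part.

Inequality \eqref{eq:glue} passes to $u_\infty$ for every $\eta$ compactly supported in $B_1^+$. Apply it to a competitor $v$ for $u_\infty$, with $\eta$ rising from $0$ to $1$ between the distances $t$ and $2t$ from $\partial B_1^+$. By Hardy's inequality its right-hand side tends to zero with $t$. Thus $u_\infty\in\mathcal M$.

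\textsc{Step 2 (constant data).}
We claim that $\sup_{w\in\mathcal M}\theta_w(0,t)\to0$ as $t\to0$. For $w\in\mathcal M$, comparison with $0$-homogeneous extensions shows that $\theta_w(0,t)$ is nondecreasing for $t\le1$. If the claim fails, there are $c>0$ and $w_i\in\mathcal M$ with $\theta_{w_i}(0,t)\ge c$ for $1/i\le t\le1$. Apply Step 1, taking for $v_i$ the constant boundary value of $w_i$. By \eqref{eq:cacc} and \eqref{eq:L2}, the limit satisfies
\[
t^{-n}\int_{B_{2t}^+}d(w_\infty,p)^2\ge c/C\qquad\text{for all }t<\tfrac12 .
\]
This contradicts (F3).

\textsc{Step 3 (conclusion).}
Given $\eps'>0$, choose $\sigma$ so that $\theta_w(0,2\sigma)\le\eps'$ for all $w\in\mathcal M$. If no $\eps_1,r_0$ work for this $\sigma$, rescaling gives a sequence as in Step 1 with $\theta_{u_i}(0,\sigma)>\eps$. By \eqref{eq:cacc}, \eqref{eq:L2} and the Poincar\'e inequality,
\[
\eps\le C\sigma^{-n}\int_{B_{2\sigma}^+}d(u_\infty,p)^2\le C\eps' .
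\]
This is false if $\eps'$ was chosen small enough.
\end{proof}

\begin{corollary}\label{co:depth}
There is $c_0>0$ such that $d_\Omega(z)M(x)\ge c_0$ whenever $z\in\sing u$, $x\in\pO$ and $|x-z|\le2d_\Omega(z)$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{la:small} with $\Lambda$ equal to twice the constant of Proposition \ref{pr:growth}, and with $\eps<3^{2-n}\eps_0$. Put $r=3d_\Omega(z)/\sigma$, and suppose that $d_\Omega(z)M(x)<c_0$ with $c_0$ small.

If $r\le r_0$, then $\theta_u(x,r)\le\Lambda$. Theorem \ref{th:ext} applied to $H$ gives an admissible $v$ with $\theta_v(x,r)\le Cr^2M(x)^2\le\eps_1$. Hence
\[
\theta_u(z,d_\Omega(z))\le3^{n-2}\theta_u(x,\sigma r)<\eps_0 .
\]
If $r>r_0$, then $d_\Omega(z)$ is bounded below, and \eqref{eq:global} gives $\theta_u(z,d_\Omega(z))\le Cc_0^2<\eps_0$. Both cases contradict (F1).
\end{proof}

\section{The linear law}\label{s:law}

\begin{proof}[Proof of Theorems \ref{th:hyp} and \ref{th:cyc}]
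Fix $r_1>0$ so that normal coordinates are smooth on $\{d_\Omega\le2r_1\}$.

\textsc{Step 1 (away from the boundary).}
Cover $\{d_\Omega\ge r_1\}$ by finitely many balls. Theorem \ref{th:int} and \eqref{eq:global} give
\[
\cH^{n-3}(\sing u\cap\{d_\Omega\ge r_1\})\le C\cE\log(2+\cE)\le C\int_{\pO}\Phi(|\nabla\vp|),
\]
where the last step is Jensen's inequality. In the virtually cyclic case the bound is $C\cE$.

\textsc{Step 2 (sorting the singular points).}
For $z\in\Omega$ let
\[
m(z)=\min\{M(x):x\in\pO,\ |x-z|\le2d_\Omega(z)\}.
\]
This is finite, and by Corollary \ref{co:depth} it is positive on $\sing u$. For $\lambda=2^k$, $k\in\Z$, put
\[
S_\lambda=\{z\in\sing u:d_\Omega(z)<r_1,\ \lambda<m(z)\le2\lambda\}.
\]
These sets cover the rest of $\sing u$. Write $O_\lambda=\{M>\lambda\}$ and $F_\lambda=\pO\setminus O_\lambda$. We claim that
\begin{equation}\label{eq:S}
\cH^{n-3}(S_\lambda)\le C\lambda^2|O_\lambda|\log\bigl(3+\lambda^{n-1}|O_\lambda|\bigr),
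\end{equation}
with no logarithm in the virtually cyclic case.

Assume that $S_\lambda\ne\emptyset$, so that $F_{2\lambda}\ne\emptyset$. On $\Omega$ define
\[
\rho=\tfrac14\Bigl(\min\bigl\{\dist(\cdot,F_\lambda)-\tfrac32d_\Omega,\ \ 3d_\Omega-\dist(\cdot,F_{2\lambda}),\ \ d_\Omega,\ \ 2r_1-d_\Omega\bigr\}\Bigr)_+,
\]
omitting the first entry if $F_\lambda=\emptyset$. Extended by zero, $\rho$ is $1$-Lipschitz. Put $s=c_0/(32\lambda)$.

Let $z\in S_\lambda$. Then $\dist(z,F_\lambda)\ge2d_\Omega(z)\ge\dist(z,F_{2\lambda})$, and Corollary \ref{co:depth} gives $d_\Omega(z)\ge c_0/(2\lambda)$. Thus $\rho(z)\ge d_\Omega(z)/8\ge2s$. It remains to check the hypotheses of Proposition \ref{pr:count}.

Consider the normal segment of length $2r_1$ starting at $x\in\pO$. If $x\in F_\lambda$, then $\rho$ vanishes on it. On any such segment, each entry of the minimum is monotone, with slope at least $\frac12$ in absolute value. So $\{0<\rho<t\}$ meets the segment in a set of length at most $Ct$. This proves (i) with $a=C|O_\lambda|$.

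If $\rho(z)\ge2s$, then $d_\Omega(z)\ge8s$, and some $x\in F_{2\lambda}$ satisfies $|x-z|<3d_\Omega(z)$. By Proposition \ref{pr:growth},
\[
\theta_u(z,d_\Omega(z))\le C\theta_u(x,4d_\Omega(z))\le C\bigl(1+\lambda^2d_\Omega(z)^2\bigr)\le C\,d_\Omega(z)^2s^{-2}.
\]
Lemma \ref{la:lip} gives $\theta_u(z,s)\le C$, which is (ii). Proposition \ref{pr:count} now proves \eqref{eq:S}.

\textsc{Step 3 (summation).}
By \eqref{eq:M},
\[
\sum_\lambda\lambda^2|O_\lambda|\le C\int_{\pO}M^2\le C\cE .
\]
This proves Theorem \ref{th:cyc}. For $n=3$ it also bounds the logarithm in \eqref{eq:S} by $C\log(2+\cE)$, which gives the second assertion of Theorem \ref{th:hyp}. In every dimension that logarithm is at most $C\log(2+\lambda)$, and
\[
\sum_\lambda\lambda^2\log(2+\lambda)|O_\lambda|\le C\int_{\pO}\Phi(M)\le C\int_{\pO}\Phi(|\nabla\vp|).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:n-1}]
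Put $I=\int_{\pO}|\nabla\vp|^{n-1}$. Since $n-1>2$, Theorem \ref{th:hyp} gives $\cH^{n-3}(\sing u)\le C(1+I)$. It is therefore enough to show that $u$ has no singular points when $I$ is small.

Extend $\vp$ to a map $v$ on the collar which is constant on normal segments. By H\"older's inequality and \eqref{eq:global},
\[
\theta_v(x,r)+E(u)\le CI^{2/(n-1)}\qquad(x\in\pO,\ r\le r_1).
\]
Apply Lemma \ref{la:small} with $\Lambda=1$ and $\eps<\min\{1,2^{2-n}\eps_0\}$; we may assume $r_0\le r_1$. For small $I$, the bound on $E(u)$ gives $\theta_u(x,r)\le\eps$ for $\sigma r_0\le r\le r_0$. Iterating the lemma extends this to all $r\le r_0$. By (F1), no singular point has $d_\Omega\le r_0/2$. The remaining points are regular because $E(u)$ is small.
\end{proof}

\section{Final remarks}\label{s:final}

\subsection{Examples}
The linear growth in Theorem \ref{th:cyc} cannot be improved. A rational map $\Sp^2\to\Sp^2$ of degree $k$ has energy $8\pi k$, and its minimizing extensions to the ball have at least $k$ singular points \cite{BCL}. The same example works in the Riemannian product of $\Sp^2$ with any closed manifold. For the failure of exponents below $2$ when $n=3$, see \cite[Section 10.1]{MMS}.

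We now show that the cubic growth described in the introduction occurs for a target with fundamental group $\Z^3$.

\begin{proposition}\label{pr:example}
There is a real-analytic metric on $\mathbb T^3\times\Sp^2$ with the following property. For $n\ge3$, $2\le p<3$ and all large $L$, there is a minimizer $u$ on $B_1\subset\R^n$ with trace $\vp$ such that
\[
\int_{\partial B_1}|\nabla\vp|^p\le CL^p,\qquad\cH^{n-3}(\sing u)\ge cL^3,
\]
where $c,C>0$ do not depend on $L$.
\end{proposition}

\begin{proof}
On $\mathbb T^3=\R^3/\Z^3$ let $F(y)=(\sin2\pi y_1,\sin2\pi y_2,\sin2\pi y_3)$ and $w_0=F/|F|$. The map $w_0$ belongs to $W^{1,p}$ for $p<3$, and it has singularities of degree $\pm1$ at the points of $\frac12\Z^3$. Let $E_0$ be its energy. For a constant $K$ to be chosen, consider the metric
\[
K\bigl(1+V(y,w)\bigr)|dy|^2+|dw|^2,\qquad V(y,w)=|F(y)\times w|^2 .
\]

\textsc{Step 1 (one cell).}
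We claim that, for some $K$, every continuous $W^{1,2}$ map $(y,w)\colon(0,1)^3\to\R^3\times\Sp^2$ satisfies
\begin{equation}\label{eq:cell}
\int_{(0,1)^3}K|\nabla y-\mathrm{Id}|^2+KV(y,w)|\nabla y|^2+|\nabla w|^2\ge E_0+\frac1K .
\end{equation}
Otherwise take counterexamples $(y_K,w_K)$ with $K\to\infty$. After integer translations and along a subsequence, $y_K\to x+b$ strongly and $w_K\rightharpoonup w$ weakly in $W^{1,2}$, for some $b\in\R^3$. Fatou's lemma gives $V(x+b,w)=0$ almost everywhere. The Sobolev function $w\cdot w_0(\cdot+b)$ therefore takes only the values $\pm1$, so $w=\pm w_0(\cdot+b)$ with a fixed sign.

This limit has energy $E_0$, so $w_K\to w$ strongly. It also has a singular point in the open cube. On a suitable small sphere around that point, a subsequence of $w_K$ converges in $W^{1,2}$, and hence the degrees converge. But $w_K$ has degree zero there, being continuous. This contradiction proves the claim, and we fix $K$ accordingly.

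\textsc{Step 2 (many cells).}
Write $x=(x',x'')\in\R^3\times\R^{n-3}$. Put $y_0(x)=Lx'+b$ and $u_0=(y_0,w_0(y_0))$. By averaging over $b\in[0,1]^3$ we can choose $b$ so that the trace $\vp$ of $u_0$ satisfies $\int_{\partial B_1}|\nabla\vp|^p\le CL^p$. Let $u=(y,w)$ be a minimizer with this trace, lifted so that $y=y_0$ on $\partial B_1$. Since $y_0$ is affine and $V(u_0)=0$, comparison with $u_0$ gives
\[
\int_{B_1}K|\nabla(y-y_0)|^2+KV(y,w)|\nabla y|^2+|\nabla w|^2\le L^2E_0\bigl(|B_1|+C/L\bigr).
\]
Call $Q\times\{x''\}\subset B_1$ a cell if $Q$ is an open cube of the grid $L^{-1}\Z^3$. The cells cover $B_1$ up to a set of volume $C/L$. By \eqref{eq:cell}, the integrand has mean at least $L^2(E_0+1/K)$ on almost every cell that misses $\sing u$. For large $L$, the cells that meet $\sing u$ must therefore fill a volume at least $c>0$. Projecting $\sing u\cap(Q\times\R^{n-3})$ to $\R^{n-3}$ for each $Q$ shows that this volume is at most $L^{-3}\cH^{n-3}(\sing u)$.
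\end{proof}

\subsection{Remarks about the logarithm}
The natural remaining question is whether $\cH^{n-3}(\sing u)\le C\cE$ for every target with hyperbolic fundamental group. We have neither a proof nor a counterexample. Lemma \ref{la:lip} and Proposition \ref{pr:growth} involve no logarithmic loss. The loss occurs only in Proposition \ref{pr:count}, through the displacement in Lemma \ref{la:tree}.

\end{document}
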